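\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Transverse Covering in Calder\'on's Problem]{Transverse Covering in Calder\'on's Problem: Critical Uniqueness and Limitations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a uniformly elliptic conductivity in $W^{1,n}(\Omega)$ is determined by its Dirichlet-to-Neumann map in every dimension $n\geq5$. With Haberman's theorem for $n=3,4$, this confirms Brown's conjecture in its critical form. The proof combines a transverse covering $L^2$ argument with refined decoupling and with the Kakeya maximal estimate that follows from OpenAI's local smoothing theorem. We also show that a strong Kakeya bound cannot be avoided in this approach.
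\end{abstract}

\maketitle

\section{Introduction}

Calder\'on's problem asks whether the electrical conductivity inside a body is determined by measurements of voltage and current on its surface \cite{Calderon}. Let $\Omega\subset\R^n$ be a bounded Lipschitz domain. A \emph{conductivity} is a real function $\gamma\in L^\infty(\Omega)$ with positive essential infimum. Its Dirichlet-to-Neumann map $\Lambda_\gamma:H^{1/2}(\partial\Omega)\to H^{-1/2}(\partial\Omega)$ is defined by
\[
\langle\Lambda_\gamma u|_{\partial\Omega},w|_{\partial\Omega}\rangle=\int_\Omega\gamma\nabla u\cdot\nabla w,
\]
where $u,w\in H^1(\Omega)$ and $\dv(\gamma\nabla u)=0$. The question is whether $\Lambda_\gamma$ determines $\gamma$.

In the plane it always does, by a theorem of Astala and P\"aiv\"arinta \cite{AP}. For $n\geq3$, Sylvester and Uhlmann \cite{SU} proved uniqueness for smooth conductivities by constructing complex geometrical optics solutions. The regularity was lowered to about $3/2$ derivatives in \cite{Brown96,PPU,BT}. Haberman and Tataru \cite{HT} introduced Bourgain-type spaces and an averaging argument, and reached $C^1$ conductivities and Lipschitz conductivities close to a constant. Caro and Rogers \cite{CR} then treated all Lipschitz conductivities.

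Brown conjectured that boundedness of the gradient is not needed, and that uniqueness holds in $W^{1,p}$ for $p>n$; see \cite{BT,Haberman}. The critical form of the conjecture is the case $p=n$, in which $\|\nabla\gamma\|_p$ is invariant under dilations. Haberman \cite{Haberman} proved the critical form for $n=3,4$. In higher dimensions, the results for unbounded gradients require more than one derivative. After work of Haberman and of Ham, Kwon, and Lee \cite{HKL}, Ponce-Vanegas \cite{PV} used bilinear restriction estimates to reach $W^{s,p}$ with
\[
s>1+\frac{n-5}{2p},\qquad n\leq p<\infty .
\]
To our knowledge, for $n\geq5$ uniqueness was not known in $W^{1,p}$ for any finite $p$.

OpenAI has recently given a proof of the Euclidean local smoothing conjecture in all dimensions \cite{OpenAI}; see \cite{WangExpo} for an exposition. By known implications, it yields the Kakeya maximal estimate, which we state as Theorem~\ref{thm:kakeya}. This is the only input to our proofs that rests on a preprint. Without it, Theorems~\ref{thm:uniqueness} and~\ref{thm:average} below are to be read as consequences of the Kakeya maximal estimate in dimensions $n-1$ and $n$.

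\subsection{The critical space in all dimensions}
Our first result is uniqueness in $W^{1,n}$ for every $n\geq5$; see Theorem~\ref{thm:uniqueness}.

We follow the strategy of \cite{HT,Haberman}, in which the complex geometrical optics solutions depend on a random direction $e$. The missing step is an estimate, on average over $e$, for $\int\nabla f\,u\bar v$. Here $f\in L^n$, and $u$ and $v$ have frequencies near the unit sphere of $e^\perp$. If these frequencies lie within $R^{-1}$ of the sphere, then $u\bar v$ is nearly constant on segments of length $R$ parallel to $e$, so the integral is controlled by the Kakeya maximal function of $f$. This costs a factor $R^\eps$, and Besicovitch sets show that the Kakeya estimate must lose something. There is no regularity to spare, so we have to improve on the Kakeya bound by a power of $R$.

The improvement comes from an argument resembling the transverse covering argument of X.~Wang \cite{Wang}, who refined the local smoothing estimates of Gan, He, Li, and Wu \cite{GHLW}. To bound a wave in $L^2$ on a set, Wang covers the set by planks transverse to the wave and sums a trace estimate over the planks. He then pairs the resulting gain with refined decoupling. We follow him in pairing an $L^2$ bound with refined decoupling, and we use two coverings. First, we cover the support of $f$ by hyperplanes that contain the direction $e$ and are transverse to $u$. The trace estimate on these hyperplanes lowers the exponent from $n$ to $n-1$ (Lemma~\ref{lem:hyperplanes}), which gives a gain whenever $f$ is concentrated. Second, if $f$ is spread out, refined decoupling produces a tube, pointing in the direction of propagation of $u$, on which averages of $f$ along $e$ are large. The geometry of the sphere forces this tube to cross the wave fronts of $f$. For each frequency of $f$ we cover the tube by slabs parallel to the wave fronts, and we sum an $L^2$ bound over the slabs. Each slab contains only a small part of the tube, and this is the gain (Lemma~\ref{lem:covering}).

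\subsection{Limitations of averaging over directions}
Our second result explains the role of the Kakeya problem. The averaged estimate that we prove in $\R^n$ implies that Besicovitch sets in $\R^{n-2}$ have Minkowski dimension at least $n-4$ (Theorem~\ref{thm:limitation}). In high dimensions, classical bounds such as those of Katz and Tao \cite{KT} give only a fixed proportion, smaller than one, of the ambient dimension. Hence any proof of the averaged estimate in all dimensions has to go well beyond them. This is a statement about the method; we do not claim that uniqueness itself implies a Kakeya bound.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} defines the multiplier norm, states the results, and records the two external estimates that we use. The averaged estimate is proved in Section~\ref{sec:average}, and uniqueness is deduced from it in Section~\ref{sec:uniqueness}. Section~\ref{sec:limitations} contains the example behind Theorem~\ref{thm:limitation}.

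\subsection*{Notation and parameters}
Throughout, $n\geq5$. Spheres carry their rotation invariant probability measures, and $N_r(E)$ is the closed $r$-neighborhood of $E$. The Fourier transform is unitary, $m(D)$ is the multiplier with symbol $m$, and $\langle\cdot,\cdot\rangle$ is the bilinear pairing. We fix an even function $\phi\in C_c^\infty(B(0,2))$ that equals $1$ on $B(0,1)$. We write $A\lessapprox B$ if $A\leq C_\eps R^\eps B$ for every $\eps>0$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for every $N$. The suprema that we integrate over $e$ are lower semicontinuous in $e$, hence measurable.

\subsection*{AI Declaration}
The proofs and the text of this paper were produced by Claude, an AI model.

\section{Preliminaries and statements of the results}\label{sec:prelim}

\subsection{The multiplier norm}
For $e\in S^{n-1}$ put
\[
\Sigma_e=S^{n-1}\cap e^\perp,\qquad
p_e(\xi)=1-|\xi|^2+2ie\cdot\xi,\qquad
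\|u\|_{X_e}=\bigl\||p_e|^{1/2}\widehat u\bigr\|_2 .
\]
This is the norm of \cite{HT}, normalized to unit frequency.

\begin{definition}
The multiplier norm of a tempered distribution $V$ in the direction $e$ is
\[
\cN_e(V)=\sup\bigl\{|\langle V,u\bar v\rangle|:u,v\in\mathcal S(\R^n),\ \|u\|_{X_e}\leq1,\ \|v\|_{X_e}\leq1\bigr\}.
\]
\end{definition}

For dyadic $\mu\leq2^{-7}$, let $u_\mu$ be the Fourier projection of $u$ to the set where $\mu/2<\dist(\xi,\Sigma_e)\leq\mu$, and let $u_\infty=u-\sum_\mu u_\mu$. We have $|p_e|\sim\dist(\cdot,\Sigma_e)$ on $N_{2^{-7}}(\Sigma_e)$ and $|p_e|\sim1+|\xi|^2$ elsewhere. Therefore
\begin{equation}\label{eq:pieces}
\|u_\mu\|_2\lesssim\mu^{-1/2}\|u\|_{X_e},\qquad \|u_\infty\|_{H^1}\lesssim\|u\|_{X_e}.
\end{equation}
The following embedding is essentially contained in \cite{Haberman}.

\begin{lemma}\label{lem:embedding}
Let $2^*=2n/(n-2)$. There is $r_0<2^*$ such that $\|u\|_r\lesssim\|u\|_{X_e}$ for $r_0\leq r\leq2^*$. Moreover, $\|\nabla(u-u_\infty)\|_{2^*}\lesssim\|u\|_{X_e}$.
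\end{lemma}

\begin{proof}
Apply the Tomas--Stein inequality on each hyperplane orthogonal to $e$, and then Bernstein's inequality in the direction $e$. This gives
\[
\|u_\mu\|_{2^*}\lesssim\mu^{\frac12+\frac1n}\|u_\mu\|_2\lesssim\mu^{\frac1n}\|u\|_{X_e}.
\]
By interpolation with \eqref{eq:pieces}, the power of $\mu$ stays positive for $r$ slightly below $2^*$, so we can sum in $\mu$. Sobolev's inequality controls $u_\infty$. The last assertion follows because $u-u_\infty$ has bounded frequencies.
\end{proof}

\subsection{Statements of the results}

\begin{theorem}\label{thm:uniqueness}
Let $n\geq5$, let $\Omega\subset\R^n$ be a bounded Lipschitz domain, and let $\gamma_1,\gamma_2\in W^{1,n}(\Omega)$ be conductivities. If $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$, then $\gamma_1=\gamma_2$.
\end{theorem}

No smallness or continuity is assumed. The theorem rests on the following estimate.

\begin{theorem}\label{thm:average}
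Let $n\geq5$. For all $f\in L^n(\R^n)$ and $1\leq j\leq n$,
\begin{equation}\label{eq:average}
\int_{S^{n-1}}\cN_e(\partial_jf)^n\,de\lesssim\|f\|_n^n .
\end{equation}
\end{theorem}

In the converse direction we have the next result, whose proof does not use \cite{OpenAI}.

\begin{theorem}\label{thm:limitation}
Suppose that \eqref{eq:average} holds in $\R^n$. If a compact set $K\subset\R^{n-2}$ contains a unit segment in every direction, then $|N_\delta(K)|\gtrsim\delta^2$ for $0<\delta<1$. In particular, the lower Minkowski dimension of $K$ is at least $n-4$.
\end{theorem}

\subsection{The Kakeya maximal estimate}
For a function $g$ on $\R^m$ and $e\in S^{m-1}$, let
\[
\cK g(e)=\sup_{L\parallel e}\int_{N_1(L)}|g|,
\]
where $L$ ranges over the lines parallel to $e$.

\begin{theorem}[Kakeya maximal estimate]\label{thm:kakeya}
Let $m\geq2$ and $R\geq1$. If $g$ is supported in a ball of radius $R$ in $\R^m$, then
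$\|\cK g\|_{L^m(S^{m-1})}\lessapprox\|g\|_{L^m(\R^m)}$.
\end{theorem}

This is the usual statement for $\delta$-tubes, dilated by $R=\delta^{-1}$. The theorem of \cite{OpenAI} states that
\[
\|e^{it\sqrt{-\Delta}}f\|_{L^p(\R^m\times[1,2])}\lesssim_\eps\|f\|_{W^{\eps,p}(\R^m)},\qquad p=\frac{2m}{m-1},\quad\eps>0 .
\]
It implies the Bochner--Riesz conjecture \cite{Sogge}, hence the restriction conjecture for the sphere \cite{Tao}, and hence Theorem~\ref{thm:kakeya} \cite[Chapter~10]{Wolff}.

We need an $L^2$ version for tubes on which the function is not concentrated. Let $g\geq0$ be bounded and supported in $B(0,3R)\subset\R^n$. For a line $L$, put
\[
A(g,L)=\frac1R\int_{N_1(L)}g,\qquad B(g,L)=\frac1R\int_{N_1(L)}g^2 .
\]
For $0<\beta\leq1$, call $L$ \emph{$\beta$-dense} for $g$ if $A(g,L)^2>\beta B(g,L)$. Let $\cD_\beta g(e)$ be the supremum of $A(g,L)^2$ over the $\beta$-dense lines parallel to $e$, or zero if there are none.

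\begin{lemma}\label{lem:dense}
We have
$\int_{S^{n-1}}\cD_\beta g(e)\,de\lessapprox\beta^{-(n-1)}R^{-n}\|g\|_2^2$.
\end{lemma}

\begin{proof}
Choose $C_0$ such that $|N_1(L)\cap B(0,3R)|\leq C_0R$ for all $L$. For dyadic $a>0$, let $\Theta_a$ be the set of directions of the $\beta$-dense lines with $a\leq A(g,L)<2a$. Let $g_a$ be the restriction of $g$ to the set where $a/(4C_0)<g\leq16a/\beta$.

Consider such a line. The values $g\leq a/(4C_0)$ contribute at most $a/4$ to $A(g,L)$. The values $g>16a/\beta$ contribute at most $\beta B(g,L)/(16a)\leq a/4$. Hence $\cK g_a\geq Ra/2$ on $\Theta_a$, and Theorem~\ref{thm:kakeya} gives
\[
a^2|\Theta_a|\lessapprox a^{2-n}R^{-n}\|g_a\|_n^n\lesssim\beta^{-(n-2)}R^{-n}\|g_a\|_2^2 .
\]
At each point, $O(\log(2/\beta))$ of the functions $g_a$ are nonzero. Summing in $a$ proves the lemma.
\end{proof}

\subsection{A weighted \texorpdfstring{$L^2$}{L2} estimate}
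Refined decoupling enters through the following theorem of Carbery, Iliopoulou, and H.~Wang.

\begin{lemma}[\cite{CIW}]\label{lem:CIW}
Let $d\geq2$, and let $u\in L^2(\R^d)$ have Fourier support in $N_{1/R}(S^{d-1})$. Let $w\geq0$ be bounded and supported in a ball of radius $2R$. Then, for every $N$,
\[
\int|u|^2w\lessapprox\Bigl[\sup_T\Bigl(\frac1{|T|}\int_Tw^{\frac{d+1}2}\Bigr)^{\frac2{d+1}}+R^{-N}\|w\|_\infty\Bigr]\|u\|_2^2 .
\]
The supremum is over the tubes $T$ of length $R$ and radius $R^{1/2}$ whose direction is within $R^{-1/2}$ of $\xi/|\xi|$ for some $\xi$ in the support of $\widehat u$.
\end{lemma}

In \cite{CIW} this is stated for the extension operator. The form above follows by integrating over the radii in $[1-R^{-1},1+R^{-1}]$ and applying the Cauchy--Schwarz inequality.

We recall the mechanism, since it is also the one used in \cite{Wang}. Let $q=2(d+1)/(d-1)$ and $r=(d+1)/2$. After pigeonholing, $u$ is a sum of $J$ wave packets of $L^2$ norm about $a$, and we integrate over a union $Y$ of $R^{1/2}$-cubes that meet about $M$ of their tubes each. Refined decoupling \cite[Theorem~4.2]{GIOW} and the $M$-fold covering of $Y$ give, respectively,
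\[
\|u\|_{L^q(Y)}^2\lessapprox M^{1/r}J^{2/q}|T|^{-1/r}a^2,
\qquad
\int_Yw^r\lessapprox\frac JM\sup_T\int_Tw^r .
\]
The powers of $M$ cancel in H\"older's inequality.

\section{Averaging: proof of Theorem~\ref{thm:average}}\label{sec:average}

\subsection{Reduction to a local problem}\label{subsec:reduction}
Let $\cM_e(V;\mu,\nu)$ be the supremum of $|\langle V,u\bar v\rangle|$ over all $u,v$ of $L^2$ norm at most $1$ with Fourier supports in $N_\mu(\Sigma_e)$ and $N_\nu(\Sigma_e)$, respectively. It is sublinear in $V$, nondecreasing in $\mu$ and $\nu$, and at most $\|V\|_\infty$. It is also symmetric in $\mu$ and $\nu$, because $\Sigma_e=-\Sigma_e$.

\begin{proposition}\label{prop:main}
There is $\delta=\delta(n)>0$ such that, for $0<\mu\leq\nu\leq2^{-7}$,
\[
\|\cM_e(\partial_jf;\mu,\nu)\|_{L^n(de)}\lesssim\mu^\delta(\mu\nu)^{1/2}\|f\|_n .
\]
\end{proposition}

This implies Theorem~\ref{thm:average}. Indeed, let $\|u\|_{X_e},\|v\|_{X_e}\leq1$, and write $u'=u-u_\infty$ and $v'=v-v_\infty$. Since $\frac1n+\frac12+\frac1{2^*}=1$, \eqref{eq:pieces} and Lemma~\ref{lem:embedding} give
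\begin{align*}
|\langle\partial_jf,u_\infty\bar v_\infty\rangle|&\lesssim\|f\|_n\|u_\infty\|_{H^1}\|v_\infty\|_{H^1}\lesssim\|f\|_n,\\
|\langle\partial_jf,u_\infty\bar v'\rangle|&\lesssim\|f\|_n\|u_\infty\|_{H^1}\|v'\|_{W^{1,2^*}}\lesssim\|f\|_n,
\end{align*}
and the same bound holds for $u'\bar v_\infty$. Consequently,
\[
\cN_e(\partial_jf)\lesssim\|f\|_n+\sum_{\mu\leq\nu\leq2^{-7}}(\mu\nu)^{-1/2}\cM_e(\partial_jf;\mu,\nu),
\]
where $\mu$ and $\nu$ are dyadic. By the proposition, the series converges in $L^n(de)$ with norm $O(\|f\|_n)$.

To prove the proposition we localize $V$. Choose a real Schwartz function $\chi$ with Fourier support in $B(0,1)$ and $\chi\geq1$ on $B(0,1/2)$. Tile $\R^n$ by cubes $Q$ of diameter $1/\mu$ and centers $x_Q$, and set
\[
\chi_Q=\chi(\mu(\cdot-x_Q)),\qquad V_Q=1_QV\chi_Q^{-2}.
\]
Then $\sum_Q\|V_Q\|_n^n\leq\|V\|_n^n$ and $\sum_Q\|\chi_Qu\|_2^2\lesssim\|u\|_2^2$, while
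\begin{equation}\label{eq:localize}
\int Vu\bar v=\sum_Q\int V_Q\,(\chi_Qu)\,\overline{(\chi_Qv)} .
\end{equation}
Multiplication by $\chi_Q$ enlarges Fourier supports by at most $\mu$. Thus, for $\mu\leq\nu$,
\begin{equation}\label{eq:localize2}
\cM_e(V;\mu,\nu)^n\lesssim\sum_Q\cM_e(V_Q;2\mu,2\nu)^n,
\end{equation}
and each $V_Q$ is supported in a ball of radius $1/(2\mu)$.

\subsection{Covering by transverse hyperplanes}
Our first estimate has the exponent $n-1$ in place of $n$.

\begin{lemma}\label{lem:hyperplanes}
Let $\mu\leq\nu\leq2^{-6}$ and $R=1/\mu$. If $V$ is supported in a ball of radius $R$, then
\[
\int_{S^{n-1}}\cM_e(V;\mu,\nu)^{n-1}\,de\lessapprox(\mu\nu)^{\frac{n-1}2}R^{-1}\|V\|_{n-1}^{n-1}.
\]
\end{lemma}

\begin{proof}
\emph{Smoothing.} Put $g_0=|V|*1_{B(0,1)}$ and $g=|V|*1_{B(0,2)}$. For $u,v$ as in the definition of $\cM_e$, we have $u\bar v=\phi(D/4)(u\bar v)$. The kernel of $\phi(D/4)$ is dominated by a summable combination of indicator functions of unit balls, and the class of pairs $(u,v)$ is translation invariant. Hence it suffices to bound $\int g_0|uv|$. After splitting $u$ into $O(1)$ pieces, we may also assume that $\widehat u$ is supported in $B(\xi_1,1/10)$ for some $\xi_1\in\Sigma_e$.

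\emph{The estimate on one hyperplane.} Let $\omega\in\Sigma_e$ with $|\omega-\xi_1|\leq1/10$, and let $H_{\omega,c}=\{x:x\cdot\omega=c\}$. The derivative of $|\xi|^2$ in the direction $\omega$ is at least $1$ on $B(\xi_1,1/10)$. So every line parallel to $\omega$ meets the support of $\widehat u$ in a set of length $O(\mu)$. By Plancherel's theorem and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:trace}
\|u\|_{L^2(H_{\omega,c})}\lesssim\mu^{1/2}\qquad(c\in\R).
\end{equation}
The hyperplane $H_{\omega,c}$ is foliated by lines $L$ parallel to $e$. On each of them, Bernstein's inequality gives
\[
\sup_L|uv|\lesssim(\mu\nu)^{1/2}\|u\|_{L^2(L)}\|v\|_{L^2(L)}.
\]
Moreover, $g_0(x)\leq g(x')$ if $|x-x'|\leq1$. Thus $\int_Lg_0\lesssim k_{\omega,c}(e)$, where $k_{\omega,c}=\cK[g|_{H_{\omega,c}}]$ is the maximal function taken in $H_{\omega,c}\cong\R^{n-1}$. Together with \eqref{eq:trace}, this yields
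\[
\int_{H_{\omega,c}}g_0|uv|\lesssim\mu\nu^{1/2}k_{\omega,c}(e)\|v\|_{L^2(H_{\omega,c})}.
\]

\emph{The covering.} Integrate in $c$. Since $k_{\omega,c}$ vanishes for $c$ outside an interval of length $O(R)$, H\"older's inequality gives
\[
\int g_0|uv|\lesssim\mu\nu^{1/2}\Bigl(\int k_{\omega,c}(e)^2dc\Bigr)^{\frac12}
\lesssim(\mu\nu)^{\frac12}\Bigl(\frac1R\int k_{\omega,c}(e)^{n-1}dc\Bigr)^{\frac1{n-1}}.
\]
This holds for a set of $\omega\in\Sigma_e$ of measure $\gtrsim1$. Averaging over that set, we obtain
\[
\cM_e(V;\mu,\nu)^{n-1}\lesssim(\mu\nu)^{\frac{n-1}2}R^{-1}\int_{\Sigma_e}\int k_{\omega,c}(e)^{n-1}\,dc\,d\omega .
\]
Now integrate in $e$. The uniform measure on orthonormal pairs $(e,\omega)$ is symmetric, so we may fix $\omega$ and integrate over $e\in\Sigma_\omega$ first. By Theorem~\ref{thm:kakeya} with $m=n-1$,
\[
\int\!\!\int_{\Sigma_\omega}k_{\omega,c}(e)^{n-1}\,de\,dc\lessapprox\|g\|_{n-1}^{n-1}\lesssim\|V\|_{n-1}^{n-1}.\qedhere
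\]
\end{proof}

We interpolate Lemma~\ref{lem:hyperplanes} with the bound $\cM_e(V;\mu,\nu)\leq\|V\|_\infty$ by the Marcinkiewicz theorem, and then sum over the cubes with \eqref{eq:localize2}. For all $V\in L^n(\R^n)$, $\mu\leq\nu\leq2^{-7}$, and $\eps>0$, this gives
\begin{equation}\label{eq:first}
\|\cM_e(V;\mu,\nu)\|_{L^n(de)}\lesssim_\eps\mu^{-\eps}\Bigl(\frac\mu\nu\Bigr)^{\frac1{2n}}(\mu\nu)^{1/2}\|V\|_n .
\end{equation}
This has the required gain when $\mu$ is much smaller than $\nu$. For $\mu=\nu$ we must use the oscillation of $V$.

\subsection{The transverse covering \texorpdfstring{$L^2$}{L2} estimate}
Let $R$ be large, let $R^{-1/100}\leq\lambda\leq1$, and put $c_1=1/(100\sqrt n)$. We say that $(u,v)$ is a \emph{transverse pair} for $e$ if $\|u\|_2,\|v\|_2\leq1$ and there are $\xi_1,\xi_2\in\Sigma_e$ with $|\xi_1-\xi_2|\geq\lambda$ such that $\widehat u$ and $\widehat v$ are supported in
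\[
N_{1/R}(\Sigma_e)\cap B(\xi_1,c_1\lambda^2)\quad\text{and}\quad N_{1/R}(\Sigma_e)\cap B(\xi_2,c_1\lambda^2),
\]
respectively. Let $\cT_e(V)$ be the supremum of $|\int Vu\bar v|$ over the transverse pairs for $e$.

\begin{lemma}\label{lem:covering}
Let $E\subset B(0,R)$ and $|V|\leq1_E$. For $R^{-1}\leq t\leq1$,
\[
|\{e\in S^{n-1}:\cT_e(V)>t\}|\lesssim R^{-1/5}\,t^{-n^2}R^{-n}|E| .
\]
\end{lemma}

\begin{proof}
\emph{The frequency decomposition.} Let $\sigma=R^{1/4}$. Choose a smooth function $\psi$, supported in $[-1,1]^n$, whose integer translates sum to $1$. For $\xi\in\sigma^{-1}\Z^n$ with $|\xi|\leq3$, define
\[
V_\xi=\psi(\sigma(D-\xi))V,\qquad g_\xi(x)=1_{B(0,3R)}(x)\sup_{|x'-x|\leq1}|V_\xi(x')| .
\]
These functions do not depend on $e$. Outside $B(0,2R)$, $V_\xi$ is negligible and rapidly decreasing.

Write $w_\rho(x)=\rho^{-n}(1+|x|/\rho)^{-2n}$. For fixed $x$, the numbers $V_\xi(x)$ are, up to a constant, Fourier coefficients of the $2\pi\sigma$-periodization of $z\mapsto V(x-z)\check\psi(z/\sigma)$. Parseval's identity and the Cauchy--Schwarz inequality therefore give $\sum_\xi|V_\xi|^2\lesssim|V|^2*w_\sigma$. Also $g_\xi^2\lesssim|V_\xi|^2*w_1$, because $V_\xi$ has bounded frequencies. Hence
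\begin{equation}\label{eq:square}
\sum_\xi g_\xi^2\lesssim1,\qquad\sum_\xi\|g_\xi\|_2^2\lesssim|E| .
\end{equation}

\emph{The function to be estimated.} Fix $e$ with $\cT_e(V)>t$, and a transverse pair with $|\int Vu\bar v|>t$. Put $\xi_0=\xi_2-\xi_1$. The integral depends only on the values of $\widehat V$ on the set
\[
\{\xi\in B(\xi_0,2c_1\lambda^2):|\xi\cdot e|\leq2/R\}.
\]
Let $\Xi$ be the set of points of $\sigma^{-1}\Z^n$ in the cube $\xi_0+[-3c_1\lambda^2,3c_1\lambda^2]^n$. Let $h$ be a Schwartz function on $\R$ such that $\int h(s)e^{-isa}ds$ equals $1$ for $|a|\leq2$ and vanishes for $|a|\geq3$. Define
\[
F_\xi(x)=\int V_\xi(x-Rse)h(s)\,ds,\qquad F=\sum_{\xi\in\Xi}F_\xi .
\]
Since $\sigma^{-1}\leq c_1\lambda^2$, we have $\int Vu\bar v=\int Fu\bar v$.

The kernel of $V\mapsto\sum_{\xi\in\Xi}V_\xi$ is, up to a constant, $\sigma^{-n}\check\psi(\cdot/\sigma)$ times a product of $n$ modulated Dirichlet kernels of period $2\pi\sigma$. It follows that $\|F\|_\infty\lesssim(\log R)^n$. Finally, $F_\xi=0$ unless
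\begin{equation}\label{eq:perp}
|\xi\cdot e|\lesssim\sigma^{-1}.
\end{equation}
Let $\Xi'$ be the set of $\xi\in\Xi$ with $F_\xi\neq0$.

\emph{The tube.} Since $\|Fu\|_2>t$, there is $s_0\in\R$ such that
\[
\int_{e^\perp}|Fu|^2(s_0e+y)\,dy>t^2\int_{e^\perp}|u(s_0e+y)|^2\,dy .
\]
From now on we regard $F$ and $F_\xi$ as functions of $y\in e^\perp$, evaluated at $s_0e+y$. They are negligible for $|y|\geq2R$. The function $u(s_0e+\cdot)$ has Fourier support in $N_{1/R}(\Sigma_e)\cap B(\xi_1,c_1\lambda^2)\cap e^\perp$. We apply Lemma~\ref{lem:CIW} with $d=n-1$ and $w=|F|^21_{B(0,2R)}$. It gives a tube $T\subset e^\perp$, of length $R$ and radius $R^{1/2}$, such that
\begin{equation}\label{eq:tube}
t^n\lessapprox\frac1{|T|}\int_T|F|^n\lessapprox\frac1{|T|}\int_T|F|^2 .
\end{equation}
Its direction $\omega$ satisfies $|\omega-\xi_1|\leq3c_1\lambda^2$.

This tube crosses the wave fronts of every $V_\xi$ with $\xi\in\Xi$. Indeed, $\xi_1$ and $\xi_2$ are unit vectors, so $\xi_1\cdot\xi_0=-|\xi_0|^2/2\leq-\lambda^2/2$. Moreover,
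\[
|\omega\cdot\xi-\xi_1\cdot\xi_0|\leq|\xi-\xi_0|+2|\omega-\xi_1|\leq(3\sqrt n+6)c_1\lambda^2\leq\lambda^2/4 .
\]
Therefore
\begin{equation}\label{eq:transverse}
|\omega\cdot\xi|\geq\lambda^2/4\qquad(\xi\in\Xi).
\end{equation}

\emph{Orthogonality.} By \eqref{eq:perp}, the Fourier supports of the functions $F_\xi$ on $e^\perp$ have boundedly overlapping $\sigma^{-1}$-neighborhoods. Since $\sigma\ll R^{1/2}$, there is a bounded function that is at least $1$ on $T$, has Fourier support in $B(0,\sigma^{-1})$, and is negligible and rapidly decreasing outside $2T$. Multiply $F$ by it and apply Plancherel's theorem. Up to a negligible error,
\[
\int_T|F|^2\lesssim\sum_{\xi\in\Xi'}\int_{2T}|F_\xi|^2 .
\]
Let $L_y=y+\R e$. Again up to a negligible error, $|F_\xi(y)|\lesssim A(g_\xi,L_y)$. The errors are harmless because $t\ge R^{-1}$. Fix a small $\eps>0$. By \eqref{eq:tube},
\begin{equation}\label{eq:lower}
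\frac1{|2T|}\int_{2T}\sum_{\xi\in\Xi'}A(g_\xi,L_y)^2\,dy\gtrsim_\eps R^{-\eps}t^n .
\end{equation}
By \eqref{eq:square}, $\sum_\xi B(g_\xi,L_y)\lesssim1$ for every $y$. Put $\beta=c_\eps R^{-\eps}t^n$, where $c_\eps>0$ is small and independent of $e$. The pairs $(\xi,y)$ for which $L_y$ is not $\beta$-dense for $g_\xi$ contribute $O(\beta)$ to the left side of \eqref{eq:lower}. So \eqref{eq:lower} remains true after we discard them.

\emph{The covering.} For $\xi\neq0$ and $i\in\Z$, define the slabs
\[
S_{\xi,i}=\{x\in\R^n:|x\cdot\xi-iR/\sigma|\leq C_1R/\sigma\},
\]
where $C_1$ is a large dimensional constant. For fixed $\xi$ they have bounded overlap. For $\xi\in\Xi'$, the set $2T$ is covered by the pieces
\[
T_{\xi,i}=\{y\in2T:|y\cdot\xi-iR/\sigma|\leq R/\sigma\},\qquad i\in\Z .
\]
By \eqref{eq:transverse}, each line parallel to $\omega$ meets $T_{\xi,i}$ in a set of length at most $8R/(\sigma\lambda^2)$. Hence $|T_{\xi,i}|\lesssim\sigma^{-1}\lambda^{-2}|2T|$.

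If $y\in T_{\xi,i}$, then \eqref{eq:perp} shows that $N_1(L_y)\cap B(0,3R)\subset S_{\xi,i}$. Thus $A(g_\xi,L_y)$ and $B(g_\xi,L_y)$ do not change when $g_\xi$ is replaced by $g_\xi1_{S_{\xi,i}}$. If in addition $L_y$ is $\beta$-dense for $g_\xi$, it follows that
\[
A(g_\xi,L_y)^2\leq\cD_\beta(g_\xi1_{S_{\xi,i}})(e).
\]
Summing over the pieces in \eqref{eq:lower}, we find
\begin{equation}\label{eq:pointwise}
\beta\lesssim\frac1{\sigma\lambda^2}\sum_{0<|\xi|\leq3}\ \sum_{i\in\Z}\cD_\beta(g_\xi1_{S_{\xi,i}})(e).
\end{equation}

\emph{Conclusion.} The functions $g_\xi1_{S_{\xi,i}}$ in \eqref{eq:pointwise} do not depend on $e$, $u$, or $v$. We integrate \eqref{eq:pointwise} over the set where $\cT_e(V)>t$, and apply Lemma~\ref{lem:dense} and \eqref{eq:square}:
\[
\beta\,|\{e:\cT_e(V)>t\}|\lessapprox\frac{\beta^{-(n-1)}R^{-n}}{\sigma\lambda^2}\sum_{\xi,i}\|g_\xi1_{S_{\xi,i}}\|_2^2
\lesssim\frac{\beta^{-(n-1)}R^{-n}}{\sigma\lambda^2}|E| .
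\]
Since $\sigma\lambda^2\geq R^{23/100}$, the lemma follows on taking $\eps$ small.
\end{proof}

\subsection{Interpolation}
We first combine Lemmas~\ref{lem:hyperplanes} and~\ref{lem:covering}. Let $|V|\leq1_E$ with $E\subset B(0,R)$. Since $\cT_e(V)\leq\cM_e(V;R^{-1},R^{-1})\leq1$, Lemma~\ref{lem:hyperplanes} gives
\[
|\{e:\cT_e(V)>t\}|\lessapprox t^{-(n-1)}R^{-n}|E| .
\]
We use this bound for $t\leq t_0:=R^{-1/(10n^2)}$ and Lemma~\ref{lem:covering} for $t>t_0$. The result is
\begin{equation}\label{eq:restricted}
\int\cT_e(V)^n\,de\lessapprox\bigl(t_0+R^{-1/5}t_0^{-n^2}\bigr)R^{-n}|E|\lesssim R^{-\frac1{10n^2}}R^{-n}|E| .
\end{equation}

Now let $V$ be any function supported in $B(0,R)$ with $\|V\|_n=1$. The part of $V$ where $|V|\leq R^{-2}$ contributes at most $R^{-2}$ to $\cT_e(V)$. The part where $|V|>R$ has $L^1$ norm at most $R^{1-n}$, and so it contributes $O(R^{1-n})$, because $\|u\|_\infty,\|v\|_\infty\lesssim1$. There remain $O(\log R)$ dyadic levels of $|V|$, and \eqref{eq:restricted} applies to each. With $\delta_0=1/(30n^3)$, we conclude that
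\begin{equation}\label{eq:second}
\|\cT_e(V)\|_{L^n(de)}\lesssim R^{-1-\delta_0}\|V\|_n .
\end{equation}
By translation invariance, this holds for $V$ supported in any ball of radius $R$.

Next let $\eta=\delta_0/(4n)$. We claim that
\begin{equation}\label{eq:diagonal}
\|\cM_e(\partial_jf;\nu,\nu)\|_{L^n(de)}\lesssim\nu^{1+\eta/2}\|f\|_n\qquad(\nu\leq2^{-7}).
\end{equation}
The product $u\bar v$ has frequencies in $B(0,4)$. So we may replace $\partial_jf$ by $\phi(D/4)\partial_jf$, whose $L^n$ norm is $O(\|f\|_n)$. In particular, by \eqref{eq:first} we may assume that $R:=1/(2\nu)$ is large. Put $\lambda=R^{-\eta}$ and write
\[
\phi(D/4)\partial_jf=V^{\rm lo}+V^{\rm hi},\qquad V^{\rm lo}=\phi\bigl(D/(2\lambda)\bigr)\partial_jf .
\]
The derivative gives $\|V^{\rm lo}\|_n\lesssim\lambda\|f\|_n$. Hence \eqref{eq:first} bounds the contribution of $V^{\rm lo}$ by the right side of \eqref{eq:diagonal}.

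For $V^{\rm hi}$ we separate the frequencies, as in the bilinear arguments of \cite{HKL,PV}. Partition $N_\nu(\Sigma_e)$ into $O(\lambda^{-2(n-2)})$ sets, each contained in a ball of radius $c_1\lambda^2/2$ centered on $\Sigma_e$. Split $u=\sum u^a$ and $v=\sum v^b$ accordingly. The Fourier transform of $V^{\rm hi}$ vanishes on $B(0,2\lambda)$, so only pairs of balls whose centers are at least $\lambda$ apart contribute. Apply \eqref{eq:localize} with $\mu=\nu$ to such a pair. After normalization, each $(\chi_Qu^a,\chi_Qv^b)$ is a transverse pair. Since $\sum_{a,b}\|u^a\|_2\|v^b\|_2\lesssim\lambda^{-2(n-2)}$, we obtain
\[
\cM_e(V^{\rm hi};\nu,\nu)\lesssim\lambda^{-2(n-2)}\Bigl(\sum_Q\cT_e(V^{\rm hi}_Q)^n\Bigr)^{1/n}.
\]
By \eqref{eq:second}, the $L^n(de)$ norm of the right side is $O(R^{-1-\delta_0/2}\|f\|_n)$. This proves \eqref{eq:diagonal}.

Finally, let $\mu\leq\nu$. By \eqref{eq:first}, and by \eqref{eq:diagonal} together with monotonicity,
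\[
\frac{\|\cM_e(\partial_jf;\mu,\nu)\|_{L^n(de)}}{(\mu\nu)^{1/2}\|f\|_n}
\lesssim_\eps\min\Bigl\{\mu^{-\eps}\Bigl(\frac\mu\nu\Bigr)^{\frac1{2n}},\ \Bigl(\frac\nu\mu\Bigr)^{\frac12}\nu^{\frac\eta2}\Bigr\}.
\]
The geometric mean of the two terms, with weights $\frac{2n+1}{2n+2}$ and $\frac1{2n+2}$, is at most
\[
\mu^{-\eps}(\mu/\nu)^{\frac1{4n}}\nu^{\frac\eta{4n+4}}\leq\mu^{\frac\eta{4n+4}-\eps}.
\]
For small $\eps$ this proves Proposition~\ref{prop:main}, and with it Theorem~\ref{thm:average}.

\section{Uniqueness: proof of Theorem~\ref{thm:uniqueness}}\label{sec:uniqueness}
Given Theorem~\ref{thm:average}, the argument is that of Haberman \cite{Haberman}, which builds on \cite{SU,Brown96,HT}. We give the details.

\medskip\noindent
\textbf{Step 1. Reduction to potentials.}

By a theorem of Brown \cite{Brown01}, on a Lipschitz domain the Dirichlet-to-Neumann map of a conductivity in $W^{1,1}(\Omega)$ determines its boundary trace. So $\gamma_1$ and $\gamma_2$ have the same trace. Extend $\frac12\log\gamma_1$ to a real, bounded, compactly supported function $a_1\in W^{1,n}(\R^n)$. Let $a_2$ equal $\frac12\log\gamma_2$ in $\Omega$ and $a_1$ elsewhere. Then $a_2\in W^{1,n}(\R^n)$ as well. We extend $\gamma_j$ by $e^{2a_j}$ and set
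\[
q_j=\Delta a_j+|\nabla a_j|^2 .
\]
Multiplication by $e^{\pm a_j}$ preserves $H^1_{\rm loc}$. The pairing $\langle q_j,ww'\rangle$ is continuous on $H^1_{\rm loc}\times H^1_{\rm loc}$ by Sobolev's inequality. If $B$ is a ball containing $\overline\Omega$ and the supports of $a_1$ and $a_2$, the product rule gives
\begin{equation}\label{eq:liouville}
\int_B\gamma_j\nabla(e^{-a_j}w)\cdot\nabla(e^{-a_j}w')=\int_B\nabla w\cdot\nabla w'+\langle q_j,ww'\rangle .
\end{equation}

Let $w_j\in H^1_{\rm loc}$ solve $\Delta w_j=q_jw_j$. Then $u_j=e^{-a_j}w_j$ solves $\dv(\gamma_j\nabla u_j)=0$. The function $e^{-a_1}w_2-u_2$ lies in $H^1$ and is supported in $\overline\Omega$, so it is an admissible test function for the equation of $u_1$. The same holds with the indices exchanged. Hence, for $(w,w')=(w_1,w_2)$ and $j=1,2$, the left side of \eqref{eq:liouville} equals $\int_B\gamma_j\nabla u_1\cdot\nabla u_2$. Subtracting, and using that $\Lambda_{\gamma_1}=\Lambda_{\gamma_2}$ is symmetric, we get
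\begin{equation}\label{eq:identity}
\langle q_1-q_2,w_1w_2\rangle=\int_\Omega(\gamma_1-\gamma_2)\nabla u_1\cdot\nabla u_2=0 .
\end{equation}

\medskip\noindent
\textbf{Step 2. Complex geometrical optics solutions.}

Let $\zeta=\tau(e+ie')$, where $\tau>0$ and $e,e'$ are orthonormal. The symbol of $\Delta+2\zeta\cdot\nabla$ is
\[
p_\zeta(\xi)=(\zeta+i\xi)\cdot(\zeta+i\xi)=\tau^2p_e(\xi/\tau+e').
\]
Let $X_\zeta$ and $Y_\zeta$ be the spaces with norms $\||p_\zeta|^{1/2}\widehat u\|_2$ and $\||p_\zeta|^{-1/2}\widehat u\|_2$. Then $\Delta+2\zeta\cdot\nabla$ maps $X_\zeta$ isometrically onto $Y_\zeta$. By Lemma~\ref{lem:embedding}, $X_\zeta$ embeds continuously in $H^1_{\rm loc}$. Let $\cN_\zeta(q)$ be the norm of multiplication by $q$ from $X_\zeta$ to $Y_\zeta$. A modulation and a dilation show that
\begin{equation}\label{eq:scaling}
\cN_\zeta(q)=\cN_e\bigl(\tau^{-2}q(\cdot/\tau)\bigr).
\end{equation}
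If $q_j\in Y_\zeta$ and $\cN_\zeta(q_j)\leq1/2$, a Neumann series gives $\psi\in X_\zeta$ with
\begin{equation}\label{eq:cgo}
(\Delta+2\zeta\cdot\nabla)\psi=q_j+q_j\psi,\qquad\|\psi\|_{X_\zeta}\leq2\|q_j\|_{Y_\zeta}.
\end{equation}
Then $w=e^{\zeta\cdot x}(1+\psi)$ lies in $H^1_{\rm loc}$ and solves $\Delta w=q_jw$.

\medskip\noindent
\textbf{Step 3. Averaging.}

Let $(e,e')$ be a uniformly random orthonormal pair. We claim that
\begin{equation}\label{eq:probability}
\cN_\zeta(q_j)\to0\quad\text{and}\quad\|q_j\|_{Y_\zeta}\to0\qquad\text{in probability as }\tau\to\infty .
\end{equation}
We have $q_j=\dv f+h$ with compactly supported $f\in L^n$ and $h\in L^{n/2}$. The norms of $f$ and $h$ are invariant under the dilation in \eqref{eq:scaling}. So Theorem~\ref{thm:average} and Lemma~\ref{lem:embedding} give, uniformly in $\tau$,
\[
\bigl(\mathbb E\,\cN_\zeta(\dv f+h)^n\bigr)^{1/n}\lesssim\|f\|_n+\|h\|_{n/2}.
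\]
Lemma~\ref{lem:embedding} also gives $\cN_e(V)\lesssim\|V\|_p$ for some $p>n/2$. Hence $\cN_\zeta(V)\lesssim\tau^{n/p-2}\|V\|_p\to0$ for $V\in C_c^\infty$. Approximating $f$ and $h$ by test functions proves the first part of \eqref{eq:probability}.

For the second part, fix $\xi\neq0$. The vector $(b,b')=(e\cdot\xi,e'\cdot\xi)/|\xi|$ has a bounded density on the unit disc, because $n\geq4$. Moreover,
\[
|p_\zeta(\xi)|=2\tau|\xi|\,\bigl|\bigl(b,\,b'+|\xi|/(2\tau)\bigr)\bigr| .
\]
It follows that $\mathbb E\,|p_\zeta(\xi)|^{-1}\lesssim|\xi|^{-1}(\tau+|\xi|)^{-1}$. Since $f\in L^2$ and $h\in L^{2n/(n+2)}$, we have $\int|\widehat q_j|^2|\xi|^{-2}d\xi<\infty$. By dominated convergence, $\mathbb E\|q_j\|_{Y_\zeta}^2\to0$.

\medskip\noindent
\textbf{Step 4. Conclusion.}

Fix $r>0$, and let $(e_1,e_2,e_3)$ be a uniformly random orthonormal triple. Put $k=re_3$ and, for $\tau>r$,
\[
\zeta_1=\tau e_1+i\Bigl(\frac k2+\sqrt{\tau^2-\tfrac{r^2}4}\,e_2\Bigr),\qquad\zeta_2=ik-\zeta_1 .
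\]
Each of $\zeta_1,\zeta_2$ has the same distribution as $\zeta$ in Step~3. Let $\kappa>0$. By \eqref{eq:probability}, with probability tending to $1$ we have
\[
\cN_{\zeta_l}(q_j)\leq1/2\quad\text{and}\quad\|q_j\|_{Y_{\zeta_l}}\leq\kappa\qquad(j,l\in\{1,2\}).
\]
On this event, let $\psi_j$ be the solution of \eqref{eq:cgo} with $\zeta=\zeta_j$, and put $q=q_1-q_2$. By \eqref{eq:identity},
\[
-\langle q,e^{ik\cdot x}\rangle=\langle q,e^{ik\cdot x}\psi_1\rangle+\langle q,e^{ik\cdot x}\psi_2\rangle+\langle q\psi_1,e^{ik\cdot x}\psi_2\rangle .
\]
Since $p_{\zeta_2}(-\xi-k)=p_{\zeta_1}(\xi)$, the complex conjugate of $e^{ik\cdot x}\psi_2$ has $X_{\zeta_1}$ norm equal to $\|\psi_2\|_{X_{\zeta_2}}$. The same holds with the indices exchanged. Each of the three terms is therefore at most $4\kappa^2$ in absolute value.

The random variable $\langle q,e^{ik\cdot x}\rangle$ does not depend on $\tau$ or $\kappa$, so it vanishes almost surely. As $\widehat q$ is continuous and $r$ is arbitrary, $q_1=q_2$.

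Finally, $b=a_1-a_2$ satisfies $\Delta b+\nabla(a_1+a_2)\cdot\nabla b=0$. Testing against the compactly supported $W^{1,n}$ function $e^{a_1+a_2}b$ gives $\int e^{a_1+a_2}|\nabla b|^2=0$. Since $b$ has compact support, $b=0$. Thus $\gamma_1=\gamma_2$.

\section{Limitations: proof of Theorem~\ref{thm:limitation}}\label{sec:limitations}
We place a plane wave on a cylinder over $K$. For every direction $e$ that is almost parallel to its wave fronts, it couples two waves that live on a common three-dimensional plate.

\medskip\noindent
\textbf{Step 1. Construction of the potential.}

Let $R=\delta^{-2}$ be large. Write $x=(x',x_{n-1},x_n)$, and let $\mathbf e_{n-1},\mathbf e_n$ be the last two coordinate vectors. Choose $\chi\in C_c^\infty(\R)$ with $\chi\geq0$ and $\chi=1$ on $[-1,1]$. Define
\[
G(x)=1_{N_\delta(K)}(x'/R)\,\chi(x_{n-1}/R)\,\chi(x_n/R),\qquad f=e^{-i\sqrt2x_n}G .
\]
Then $\|f\|_n^n\lesssim R^n|N_\delta(K)|$.

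\medskip\noindent
\textbf{Step 2. Construction of the waves.}

Let $e\in S^{n-1}$ satisfy $|e\cdot\mathbf e_n|\leq R^{-1}$ and $|e'|\geq1/2$, where $e'$ consists of the first $n-2$ coordinates of $e$. These directions form a set of measure $\gtrsim R^{-1}$. Let $\vartheta=(e'/|e'|,0,0)$, and let $\Pi$ be the span of $\vartheta$, $\mathbf e_{n-1}$, and $\mathbf e_n$. Note that $e\in\Pi$. Choose a unit vector $\omega\perp e$ in the span of $\vartheta$ and $\mathbf e_{n-1}$, and put
\[
\xi_\pm=(\omega\pm\mathbf e_n)/\sqrt2 .
\]

Let $\pi$ be the orthogonal projection onto $\Pi$, and let
\[
P=\{\xi:|\pi\xi|\leq R^{-1},\ |\xi-\pi\xi|\leq R^{-1/2}\}.
\]
The vectors $\xi_\pm$ are unit vectors in $\Pi$ with $|\xi_\pm\cdot e|\leq R^{-1}$. Hence $|p_e|\lesssim R^{-1}$ on $\xi_\pm+P$. Since $K$ contains a unit segment parallel to $e'$, we have $G=1$ on a translate $P^*$ of
\[
\{x:|\pi x|\leq R/2,\ |x-\pi x|\leq R^{1/2}/2\}.
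\]
Take a Schwartz function $U$ with Fourier support in $P$ such that $|U|\geq1$ on $P^*$ and $\|U\|_2^2\lesssim|P^*|$. Then $u=e^{i\xi_+\cdot x}U$ and $v=e^{i\xi_-\cdot x}U$ satisfy
\[
\|u\|_{X_e}\|v\|_{X_e}\lesssim R^{-1}|P^*| .
\]

\medskip\noindent
\textbf{Step 3. Conclusion.}

We have
\[
\langle\partial_nf,u\bar v\rangle=\int\bigl(-i\sqrt2\,G+\partial_nG\bigr)|U|^2,
\]
and the imaginary part has absolute value at least $\sqrt2\,|P^*|$. Therefore $\cN_e(\partial_nf)\gtrsim R$ for all the directions of Step~2. Now \eqref{eq:average} gives $R^{n-1}\lesssim R^n|N_\delta(K)|$, that is, $|N_\delta(K)|\gtrsim\delta^2$. This proves Theorem~\ref{thm:limitation}.

\end{document}
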